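\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
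\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Well-packed ideal classes]{Well-packed ideal classes in all totally complex quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every totally complex quartic field without a real quadratic
subfield has infinitely many ideal classes whose packing density exceeds an
absolute positive constant. Short arguments for the remaining fields then
complete a proof of McMullen's conjecture on number fields of unit rank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$. A {\it lattice} in $K$ is a subgroup
$J \cong \bbZ^{d}$, and an {\it ideal class} is a lattice taken up to
multiplication by $K^{*}$. Thus we allow the ideals of all the orders of $K$.
Following McMullen \cite{Mc}, the {\it packing density} of $J$ is
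$$
\delta(J)=\frac{\min \left\{ |\Nm x| : 0 \neq x \in J \right\}}{|\disc J|^{1/2}}.
$$
It depends only on the class of $J$, and Minkowski's theorem bounds it above in
terms of $d$. A lower bound says that the periodic torus orbit attached to $J$
stays in a fixed compact part of $\SL_{d}(\bbR)/\SL_{d}(\bbZ)$ (compare \cite{ELMV}).

When $K$ is real quadratic, ideal classes correspond to periodic continued
fractions, and $1/\delta(J)$ is comparable to the largest partial quotient.
Wilson \cite{W} and McMullen \cite{Mc} showed that each such field has
infinitely many ideal classes with $\delta(J) \geq \delta_{K}>0$. This fails for
imaginary quadratic fields, and a conjecture of Cassels and Swinnerton-Dyer
\cite{CS} predicts that it fails for totally real cubic fields too. In 2009,
McMullen \cite[\S 1]{Mc} proposed that unit rank one is always enough.

\begin{conjecture}[McMullen]
If the unit group of $K$ has rank one, then there is $\delta_{K}>0$ such that
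infinitely many ideal classes of $K$ satisfy $\delta(J) \geq \delta_{K}$.
\end{conjecture}

Apart from the real quadratic fields, this concerns the complex cubic and the
totally complex quartic fields. The construction in \cite{Mc} is one for
$2 \times 2$ matrices. It extends to the Bianchi groups, and so it reaches quartic
fields with a quadratic subfield, with a constant depending on the field. We know
of no earlier result for a quartic field without such a subfield.

McMullen also asked whether one constant serves for all real quadratic fields.
Mercat \cite{Me} deduced this from Zaremba's conjecture, that every positive
integer is the denominator of a reduced fraction with absolutely bounded partial
quotients. Bourgain and Kontorovich \cite{BK} proved Zaremba's conjecture for
almost all integers. Proofs for all primes and for all integers have been
announced in recent preprints of Shkredov \cite{Sh} and Zhang \cite{Z}. We do not
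use those preprints; Section~\ref{sect:remarks} explains the connection.

\section{Results}

Our main result settles the quartic case, with a constant that does not depend on
the field unless the field is CM.

\begin{theorem}
\label{thm:1}
There is an absolute constant $\delta_{0}>0$ such that every totally complex
quartic field with no real quadratic subfield has infinitely many ideal classes
with $\delta(J) \geq \delta_{0}$.
\end{theorem}

The other fields of unit rank one are much easier, and we treat them in
Section~\ref{sect:thm2}.

\begin{theorem}
\label{thm:2}
McMullen's conjecture is true for every number field of unit rank one.
\end{theorem}

Theorem~\ref{thm:1} rests on a result about ordinary continued fractions. Put
$M_{j}=\smat{j}{1}{1}{0}$. For an integer $B \geq 2$, let
$\cG \subset \SL_{2}(\bbZ)$ be the semigroup generated by the $M_{i}M_{j}$ with
$1 \leq i,j \leq B$, and write $|g|=g_{11}$ for $g \in \cG$. Given a large real
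number $\lambda$, we always put
$$
\mu=\lambda^{0.68}, \qquad N=\lambda^{0.32}, \qquad Q=\lambda^{0.005}.
$$

\begin{theorem}
\label{thm:3}
There is an absolute constant $B$ with the following property. Let $\lambda$ be
sufficiently large and let $n$ be an integer with $\lambda/3 \leq n \leq 3\lambda$.
For at least three quarters of the primes $q \in [Q,2Q]$, there are at least
$\lambda^{0.999}$ distinct matrices
$$
\Gamma=\beta \mat{1}{k}{0}{q} \alpha \quad \text{with} \quad \Gamma_{11}=n,
$$
where $\alpha,\beta \in \cG$, $|\alpha| \asymp \mu$, $|\beta| \asymp N$ and
$k=-q\beta_{12}/\beta_{11}+O(1)$ is an integer. The implied constants are absolute.
\end{theorem}

\begin{remark}
To prove Theorem~\ref{thm:1}, we construct a matrix in $\SL_{4}(\bbZ)$ whose
eigenvalues are the squares of the conjugates of a given unit. It has the form
$\gamma S \gamma^{\tp} S'$, where the symmetric parts of $S$ and $S'$ have rank
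one. For $2 \times 2$ matrices, this is the form used by Mercat \cite{Me}. In
dimension four there are three coefficients to match. Theorem~\ref{thm:3} provides
the outer two. The middle one is linear in an integer $t$, which can move through
a long interval without any loss of packing density.
\end{remark}

\section{Preliminary Lemmas}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\be_{1},\be_{2}$ for
the standard basis of $\bbR^{2}$, and $e(x)=e^{2\pi i x}$. Implied constants may
depend on $B$, on an arbitrarily small $\eps>0$, and on the constants implied in
the hypotheses.

Let $d \in \{2,3,4\}$. Put $\iota=2$ if $d=3$ and $\iota=1$ otherwise, and set
$\langle g \rangle=\max \left( \|g\|, \|g^{-1}\|^{\iota} \right)$. We call
$g \in \GL_{d}(\bbZ)$ {\it $T$-tame} if for each $1 \leq s \leq T$ there is a
factorisation
\begin{equation}
\label{eq:tame}
g=g'g'' \ \text{ in } \GL_{d}(\bbZ), \qquad
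\langle g' \rangle \ll T/s, \qquad \langle g'' \rangle \ll s.
\end{equation}
The transpose of a $T$-tame matrix is $T$-tame. The product of a $T_{1}$-tame and a
$T_{2}$-tame matrix is $T_{1}T_{2}$-tame.

\begin{lemma}
\label{lem:packed}
Let $K$ be a complex cubic or totally complex quartic field, of degree $d$. Let
$\sigma_{1},\sigma_{2}$ represent its infinite places, with $\sigma_{1}$ real if
$d=3$. Let $\omega$ be a unit with $T=|\sigma_{1}\omega| \geq 2$ and
$|{\rm Im}\, \sigma\omega| \geq |\sigma\omega|/2$ for all non-real embeddings
$\sigma$. Suppose that $W \in \GL_{d}(\bbZ)$ is $T$-tame and has the same
characteristic polynomial as $\omega$.

Identify $\bbQ^{d}$ with $K$ so that $W$ acts as $\omega$, and let $J$ correspond
to $\bbZ^{d}$. Then $\delta(J) \gg 1$. Moreover, the matrix of any $\theta \in K$
has norm $\ll \max_{\sigma} |\sigma\theta|$.
\end{lemma}

\begin{proof}
The conjugates of $\omega$ are distinct, so the identification is possible. Write
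$x=\sum_{\sigma} \sigma(x)v_{\sigma}$ with complex eigenvectors $v_{\sigma}$ of $W$,
and put $v_{i}=v_{\sigma_{i}}$. Factor $W=g'g''$ as in \eqref{eq:tame}, taking
$g''=I$ when $s=1$, and put $\|x\|_{s}=\|g''x\|$.

As $g''W(g'')^{-1}=g''g'$, the operator norms of $W$ and $W^{-1}$ for
$\|\cdot\|_{s}$ are $O(T)$ and $O(T^{1/\iota})$. The eigenvalue $\sigma_{1}\omega$
is at distance $\gg T$ from the other eigenvalues of $W$, and $1/\sigma_{2}\omega$
is at distance $\gg T^{1/\iota}$ from the other eigenvalues of $W^{-1}$. By Lagrange
interpolation, all the eigenprojections have norm $O(1)$. With $s=1$, this gives
the last assertion. In general it gives
\begin{equation}
\label{eq:norm-s}
\|x\|_{s} \asymp |\sigma_{1}x|\, \|v_{1}\|_{s}+|\sigma_{2}x|\, \|v_{2}\|_{s}
\qquad (x \in \bbR^{d}).
\end{equation}
Comparing the volumes of the unit balls, we find that
\begin{equation}
\label{eq:vol}
\|v_{1}\|_{s}^{d-2}\, \|v_{2}\|_{s}^{2} \asymp |\disc J|^{-1/2}.
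\end{equation}

Since $\|g'g''v_{1}\|=T\|v_{1}\|$, \eqref{eq:tame} forces
$\|v_{1}\|_{s} \asymp s\|v_{1}\|$. Hence
$\|v_{1}\|_{s}/\|v_{2}\|_{s} \asymp s^{d/2}\|v_{1}\|/\|v_{2}\|$. Now let
$0 \neq x \in J$. Multiplying $x$ by $\omega$ multiplies $|\sigma_{1}x/\sigma_{2}x|$
by $T^{d/2}$. So we may assume that the two terms in \eqref{eq:norm-s} are
comparable for some $1 \leq s \leq T$. As $\|x\|_{s} \geq 1$, both are $\gg 1$, and
\eqref{eq:vol} yields $|\Nm x| \gg |\disc J|^{1/2}$.
\end{proof}

For a $2 \times 2$ matrix $Z$, put $U(Z)=\smat{I}{Z}{0}{I}$.

\begin{lemma}
\label{lem:triang}
Let $g_{1},g_{2} \in \GL_{2}(\bbZ)$ be $T$-tame with $\|g_{i}\| \asymp T$. If
$g=\smat{g_{1}}{Z}{0}{g_{2}} \in \GL_{4}(\bbZ)$ satisfies $\langle g \rangle \ll T$,
then $g$ is $T$-tame.
\end{lemma}

\begin{proof}
Both $Z$ and $g_{1}^{-1}Zg_{2}^{-1}$ are $O(T)$. Choose orthonormal bases in which
each $g_{i}$ is diagonal, with its large entry first. In these bases,
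$Z_{22} \ll 1/T$ and the other entries of $Z$ are $O(T)$. So
$Z=Z_{1}g_{2}+g_{1}Z_{2}$ with bounded real matrices $Z_{1},Z_{2}$; that is,
$g=U(Z_{1})\diag(g_{1},g_{2})U(Z_{2})$.

Factor $g_{i}=g_{i}'g_{i}''$ as in \eqref{eq:tame}, and choose a bounded real
matrix $Z_{3}$ such that $(g_{1}')^{-1}Z_{1}g_{2}'-Z_{3}$ is integral. Then
$$
g'=U(Z_{1})\diag(g_{1}',g_{2}')U(-Z_{3}), \qquad
g''=U(Z_{3})\diag(g_{1}'',g_{2}'')U(Z_{2})
$$
have product $g$ and the required norms. The first lies in $\GL_{4}(\bbZ)$, and
therefore so does the second.
\end{proof}

We recall some facts about $\cG$. It is a free semigroup, closed under
transposition. The entries of $g \in \cG$ are positive and $\asymp |g|$, so any one
row or column determines $g$ up to $O(1)$ choices. Also
$|g||g'| \leq |gg'| \leq 2|g||g'|$. Hence $g$ can be cut so that its right-hand
factor has any prescribed size between $1$ and $|g|$, up to a bounded factor, and
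there are $O(1)$ such cuts. In particular, $g$ is $|g|$-tame. By Hensley
\cite{H1,H2},
\begin{equation}
\label{eq:hensley}
\# \{ g \in \cG : |g| \leq T \} \asymp T^{2-\eta} \qquad (T \geq 2),
\end{equation}
where $\eta=\eta(B)>0$ tends to $0$ as $B \to \infty$.

Put $E=\smat{0}{1}{-1}{0}$, so that $ZEZ^{\tp}=(\det Z)E$. For $j=1,2$, define
$S_{j}(t)$ by the first formula below; the second follows by multiplying out.
\begin{equation}
\label{eq:S}
\begin{aligned}
S_{j}(t)&=\mat{tE+\be_{1}\be_{1}^{\tp}}{M_{j}}{-M_{j}}{0},\\
S_{j}(t)^{-\tp}&=\mat{0}{M_{j}^{-1}}{-M_{j}^{-1}}{tE+\be_{2}\be_{2}^{\tp}}.
\end{aligned}
\end{equation}
These matrices have determinant $1$, and
\begin{equation}
\label{eq:shift}
U(Z)S_{j}(t)U(Z)^{\tp}=S_{j}(t+\rho), \quad \text{where } \rho E=M_{j}Z^{\tp}-ZM_{j}.
\end{equation}

\begin{lemma}
\label{lem:S}
{\rm (a)} Let $g=\diag(g_{1},g_{2})$ with $g_{i} \in \pm\cG$ and $\|g_{i}\| \asymp T$.
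For every integer $t \ll T^{2}$, the matrix $gS_{j}(t)g^{\tp}$ is $T^{2}$-tame.

\noindent
{\rm (b)} Let $\Gamma_{1},\Gamma_{2}$ be real $2 \times 2$ matrices with determinant
$q \neq 0$ and top left entries $n_{1},n_{2}$. Put
$D=\diag(\Gamma_{1},q^{-1}\Gamma_{2})$. For real $\tau,\tau'$, the eigenvalues of
$DS_{1}(\tau)D^{\tp}S_{j}(\tau')^{\tp}$ are the squares of the roots of
$$
X^{4}-n_{1}X^{3}
-\left( q\tau\tau'+q^{-1}\tr \left( \Gamma_{1}M_{1}\Gamma_{2}^{\tp}M_{j} \right) \right)X^{2}
+n_{2}X+1.
$$
\end{lemma}

\begin{proof}
(a) By \eqref{eq:S} and $\det g_{i}=1$, this matrix and its inverse are $O(T^{2})$.
Exchange its two block columns. The result is block triangular, with diagonal blocks
$g_{1}M_{j}g_{2}^{\tp}$ and $-g_{2}M_{j}g_{1}^{\tp}$. These are $T^{2}$-tame and, by
positivity, have norm $\asymp T^{2}$. So Lemma~\ref{lem:triang} applies.

(b) Write $DS_{1}(\tau)D^{\tp}=\Omega_{1}+v_{1}v_{1}^{\tp}$ and
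$S_{j}(\tau')^{-\tp}=\Omega_{2}+v_{2}v_{2}^{\tp}$, where the $\Omega_{i}$ are
skew-symmetric, $v_{1}=(\Gamma_{1}\be_{1},0)$ and $v_{2}=(0,\be_{2})$. Put
$$
f(X)=\Pf \left( X^{2}\Omega_{2}-X \left( v_{1}v_{2}^{\tp}-v_{2}v_{1}^{\tp} \right)-\Omega_{1} \right).
$$
For a skew-symmetric $4 \times 4$ matrix $\Omega$, we have
$$
\det \left( \Omega+xy^{\tp} \right)=\Pf(\Omega)\Pf \left( \Omega+xy^{\tp}-yx^{\tp} \right),
$$
both sides being $(1+y^{\tp}\Omega^{-1}x)\det\Omega$ when $\Omega$ is invertible.
Take for $\Omega$ the matrix in the definition of $f$, with $x=Xv_{2}+v_{1}$ and
$y=Xv_{2}-v_{1}$. This gives
$$
\det \left( X^{2}S_{j}(\tau')^{-\tp}-DS_{1}(\tau)D^{\tp} \right)=f(X)f(-X).
$$
Now $\Pf \smat{sE}{Z}{-Z^{\tp}}{s'E}=ss'-\det Z=ss'+\det(ZM_{j})$, so
$$
f(X)=-q\tau\tau'X^{2}
+\det \left( X^{2}I-X\Gamma_{1}\be_{1}\be_{1}^{\tp}-q^{-1}\Gamma_{1}M_{1}\Gamma_{2}^{\tp}M_{j} \right).
$$
Expanding gives the stated polynomial. In particular, the coefficient of $X$ is
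$q\,\be_{1}^{\tp}M_{j}^{-1}\Gamma_{2}^{-\tp}M_{1}^{-1}\be_{1}
=q\,\be_{2}^{\tp}\Gamma_{2}^{-\tp}\be_{2}=n_{2}$.
\end{proof}

Next we need measures on $\cG$ that are well distributed in residue classes;
measures with a similar purpose appear in \cite{Bo,BK}. Give
$\SL_{2}(\widehat{\bbZ})$ its Haar probability measure. We say that a probability
measure $\nu$ on $\cG$ is {\it flat up to $L$} if there is a function
$\Delta=1+\sum_{1<k \leq L}\Delta_{k}$ on $\SL_{2}(\widehat{\bbZ})$ such that
\begin{itemize}
\item $\Delta_{k}$ is real, depends only on the class modulo $k$, and satisfies
$|\Delta_{k}| \leq k^{-10}$;
\item $\sum_{g}\nu(g)\phi(g)=\int \phi\Delta$ whenever $\phi$ depends only on the
class modulo some $k \leq L$.
\end{itemize}
Then $1/2 \leq \Delta \leq 2$. Flatness is preserved by convolution, on either side,
with any probability measure on $\cG$.

\begin{lemma}
\label{lem:flat}
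There is an absolute constant $c_{0}>0$ such that, for all large $B$ and then all
large $T$, there is a probability measure $\nu_{T}$ on $\{g \in \cG: |g| \asymp T\}$
which is flat up to $T^{c_{0}}$ and satisfies $\nu_{T}(g) \ll T^{\eta-2}$.
\end{lemma}

\begin{proof}
We use the multiplicity argument of Sarnak and Xue \cite{SX}. Put $T_{1}=T^{1/100}$.
Let $\nu$ be the uniform measure on $\{g \in \cG: T_{1} \leq |g| \leq CT_{1}\}$,
where the constant $C$ is so large that this set has $\asymp T_{1}^{2-\eta}$ elements.

By \cite[Theorem~3.2]{NS}, there is an absolute constant $C_{1}$ such that, for
$s \gg k^{C_{1}}$, each class modulo $k$ contains $O(s^{2}/k^{3})$ elements of
$\SL_{2}(\bbZ)$ of norm at most $s$. Put $c_{0}=1/(100C_{1})$ and let
$k \leq T^{c_{0}}$. Cutting off a right-hand factor of size $\asymp k^{C_{1}}$ and
using \eqref{eq:hensley} for the other factor, we see that each class modulo $k$
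has $\nu$-measure $\ll k^{C_{1}\eta-3}$. This is $O(k^{-5/2})$ for large $B$.

An irreducible representation $\pi$ of $\SL_{2}(\widehat{\bbZ})$ of exact level $k$
has dimension $\gg k^{9/10}$. (This is standard; for prime powers see
\cite[Lemma~7.1]{BG}.) Plancherel's formula gives
$\dim\pi \cdot \|\widehat{\nu}(\pi)\|^{2} \ll k^{3}k^{-5/2}$, so
$\|\widehat{\nu}(\pi)\| \ll k^{-1/5}$. Hence the terms of exact level $k$ in the
Fourier expansion of the $100$-fold convolution $\nu^{*100}$ sum to $O(k^{3-20})$.
This is at most $k^{-10}$ once $k$ exceeds some constant $k_{0}$.

As $\cG$ generates the group $\SL_{2}(\bbZ)$, it maps onto every finite quotient. So
there is a finitely supported probability measure $\nu_{0}$ on $\cG$ that is uniform
modulo $k_{0}!$. Convolving with it removes the levels $1<k \leq k_{0}$, and we take
$\nu_{T}=\nu_{0}*\nu^{*100}$. The bound for $\nu_{T}(g)$ holds because $g$ has $O(1)$
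factorisations into factors of the given sizes.
\end{proof}

In the next lemma, it is the Kim--Sarnak bound that allows $\mu$ to exceed
$\lambda^{2/3}$. We shall need this in Section~\ref{subsect:cong}.

\begin{lemma}
\label{lem:hecke}
Let $\upsilon>0$ be a sufficiently small absolute constant, $V=\lambda^{\upsilon}$ and
$G=\lambda^{1/2}/V$. Let $n \asymp \lambda$ and $r \leq V^{1/4}$ be positive integers
and let $p_{0} \in \bbZ$. Let $\Phi:\bbR \to [0,1]$ be smooth and supported in a fixed
bounded interval, with $\Phi' \ll V^{1/4}$. Then, for any real weights
$w(\gamma),w'(g) \ll 1$,
$$
\sum_{\gamma,g} w(\gamma)w'(g)
\Bigg( \sum_{p \equiv p_{0} \, (r)} \Phi \left( \frac{n\alpha_{22}-p\alpha_{21}}{N} \right)
-\frac{N}{r\alpha_{21}}\int\Phi \Bigg) \ll \lambda^{1+\eps}V^{-3/4}.
$$
Here $\gamma,g \in \cG$ satisfy $|\gamma| \asymp \mu/G$ and $|g| \asymp G$, we write
$\alpha=\gamma g$, and $p$ runs over integers.
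\end{lemma}

\begin{proof}
Vectors are rows in this proof. Put $T=(\mu/G)^{2}=\lambda^{0.36}V^{2}$ and
$\Lambda=V^{2}/r$.

{\it Reduction to a variance.} For real $p$, the vector $y=(n,p)\alpha^{-1}$ has
$y_{1}=n\alpha_{22}-p\alpha_{21}$ and $y_{1}\alpha_{11}+y_{2}\alpha_{21}=n$. So
$y_{1} \ll N$ implies that $y_{2} \ll N$ and that $(n,p)g^{-1}=y\gamma$ has norm
$\asymp \lambda/G \asymp V\sqrt{n}$. Fix smooth cutoffs $\omega_{1}$ and $\omega_{2}$,
compactly supported in $(0,\infty)$ and $\bbR$ and equal to $1$ on large enough
intervals. Define
$$
f(\bc)=\omega_{1} \left( \frac{\|\bc\|}{V} \right) \sum_{\gamma} w(\gamma)
\Phi \left( \frac{y_{1}}{N} \right) \omega_{2} \left( \frac{y_{2}}{N} \right),
\quad \text{where } y=\sqrt{n}\,\bc\gamma^{-1}.
$$
In a non-zero term, the second row of $\gamma$ makes an angle $O(1/T)$ with the line
through $\bc$. This row is primitive, of length $\asymp \sqrt{T}$, so there are $O(1)$
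such terms. Thus
\begin{equation}
\label{eq:f}
f \ll 1, \qquad \bc \cdot \nabla f(\bc) \ll V^{1/4}, \qquad \nabla f \ll V^{1/4}T/V.
\end{equation}

For $x \in \SL_{2}(\bbR)$ with first row $\bc$ and second row $\bb$, put
$$
D(x)=\sum_{s \in \bbZ} f(\bc+sr\bb)-\int_{\bbR} f(\bc+sr\bb)\,ds.
$$
The coefficient of $w'(g)$ in the lemma is $D(A/\sqrt{n})$, where
$A=\smat{n}{p}{0}{1}g^{-1}$ for any $p \equiv p_{0} \bmod r$. The matrix $A/\sqrt{n}$
has $\|\bb\| \asymp 1/V$, and it has $\|\bc\| \ll V$ for $\gg \Lambda$ of these $p$.
Let $\chi(x) \geq 0$ be a product of fixed smooth cutoffs in $V\|\bb\| \asymp 1$ and
$\|\bc\|/V \ll 1$, equal to $1$ at all these matrices. We shall show that
\begin{equation}
\label{eq:var}
\sum_{\det A=n} (\chi D^{2})(A/\sqrt{n}) \ll \lambda^{1+\eps}V^{1/2}\Lambda,
\end{equation}
the sum being over integer matrices. As there are $O(G^{2})$ choices of $g$, the lemma
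then follows from the Cauchy--Schwarz inequality. By the divisor bound, only
$O(\lambda^{1+\eps})$ of the matrices $A/\sqrt{n}$ have $\|\bb\| \ll 1/V$ and
$\|\bc\| \ll V$.

{\it From the sum to an integral.} Give $\SL_{2}(\bbR)/\SL_{2}(\bbZ)$ volume $1$. On
its $L^{2}$-space, the $n$-th Hecke operator multiplies constants by
$\varsigma(n)=\sum_{k|n}k$. On their orthogonal complement it has norm
$\ll n^{1/2+7/64+\eps}$, by the bounds of Kim and Sarnak \cite[Appendix~2]{K} and of
Deligne. Unfolding, for bounded $F,\psi$ of compact support we get
\begin{equation}
\label{eq:KS}
\sum_{\det A=n} \int \psi(x)F \left( \frac{xA}{\sqrt{n}} \right) dx
=\varsigma(n)\int F\int\psi+O \left( n^{39/64+\eps}\|\widetilde{F}\|_{2}\|\widetilde{\psi}\|_{2} \right),
\end{equation}
where the tilde denotes summation over right translates by $\SL_{2}(\bbZ)$.

Expand $\chi D^{2}$ as an integral of the functions
$$
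F(x)=\chi(x)f(\bc+sr\bb)f(\bc+s'r\bb), \qquad s,s' \ll \Lambda,
$$
against counting measure minus Lebesgue measure in each of $s$ and $s'$. The pairs
with $|s-s'|<1$ contribute $O(\lambda^{1+\eps}\Lambda)$ both to the sum in
\eqref{eq:var} and to $\varsigma(n)\int\chi D^{2}$.

For any other pair, $\Pi=\smat{1}{sr}{1}{s'r}$ satisfies $\|\Pi^{\pm 1}\| \ll V^{2}$.
Let $\psi$ be the indicator function, normalised to have integral $1$, of
$$
\left\{ \Pi^{-1}\xi\Pi : \xi \in \SL_{2}(\bbR),\ |\xi_{11}-1| \leq V^{-20},\
|\xi_{12}|,|\xi_{21}| \leq V^{-20}/T \right\}.
$$
This set lies within $O(V^{-16})$ of $I$ and has volume $\asymp V^{-60}T^{-2}$. So
$\|\widetilde{\psi}\|_{2} \ll V^{30}T$, while $\|\widetilde{F}\|_{2} \ll V^{4}$. The
arguments of $f$ in $F(x)$ are the two rows of $\Pi x$. Hence, by \eqref{eq:f}, left
translation by an element of the set changes $F$ by $O(V^{-14})$. Since
$39/64+0.36<1$ and $\upsilon$ is small, \eqref{eq:KS} gives
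$$
\sum_{\det A=n}F(A/\sqrt{n})=\varsigma(n)\int F+O \left( \lambda V^{-10} \right).
$$
As $\Lambda^{2} \leq V^{4}$, it remains to show that $\int\chi D^{2} \ll V^{1/2}\Lambda$.

{\it The integral.} Write $\bb=\rho^{-1}\be$ and $\bc=\rho(\be'+\zeta\be)$, where
$\be',\be$ is an oriented orthonormal basis. Haar measure is proportional to
$\rho^{-1}d\rho\,d\zeta\,d\be$, and on the support of $\chi$ we have $\rho \asymp V$
and $\zeta \ll 1$. Fix $\be$ and put $f_{\rho}(\zeta)=f(\bc)$. By Poisson summation and
Parseval's identity,
$$
\int_{\zeta \ll 1} D^{2}\,d\zeta \ll \Lambda^{2}\sum_{k \neq 0} f^{*}(k\rho^{2}/r),
\quad \text{where } f^{*}(\xi)=\sup_{\rho \asymp V}|\widehat{f_{\rho}}(\xi)|^{2}.
$$
We have
$f^{*} \ll \int_{\rho \asymp V} ( |\widehat{f_{\rho}}|^{2}+|\rho\,\partial_{\rho}\widehat{f_{\rho}}|^{2} )\,d\rho/\rho$.
So $\int f^{*} \ll V^{1/2}$, by \eqref{eq:f} and Plancherel's theorem. Finally,
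$$
\sum_{k \neq 0}\int_{\rho \asymp V} f^{*}(k\rho^{2}/r)\frac{d\rho}{\rho}
\ll \sum_{k \geq 1}\frac{1}{k\Lambda}\int_{|\xi| \asymp k\Lambda}f^{*}(\xi)\,d\xi
\ll \frac{V^{1/2}}{\Lambda},
$$
as required.
\end{proof}

Our last lemma shows that the matrices of Theorem~\ref{thm:3} seldom coincide
modulo a prime of size $N^{2}$.

\begin{lemma}
\label{lem:coll}
Let $|n| \asymp \lambda$ and let $q$ and $a \asymp N^{2}$ be primes not dividing $n$.
Among the integer matrices $\Gamma$ with $\Gamma_{11}=n$, $\det\Gamma=q$ and
$\|\Gamma\| \ll \lambda$, there are $O(\lambda^{0.9+\eps})$ pairs of distinct matrices
whose off-diagonal entries agree modulo $a$.
\end{lemma}

\begin{proof}
Let the off-diagonal entries be $(p,p^{*})$ and $(p+ia,p^{*}+ja)$, so that
$i,j \ll L=\lambda^{0.36}$. Both products are $-q$ modulo $n$. Hence $\gcd(p,n)=1$ and
$jp^{2}+ijap-iq \equiv 0 \bmod n$. If one of $i,j$ vanishes, then so does the other.
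So $v=ij \neq 0$, and
$$
(2jp+va)^{2} \equiv v(va^{2}+4q) \pmod{n}.
$$
Let $r$ be the greatest common divisor of $n$ and the right-hand side. Then that side
has $O(\lambda^{\eps}r^{1/2})$ square roots modulo $n$. Each gives
$O(\gcd(j,n))=O(\min(L,r))$ values of $p$. Given $r$, the integer $v \ll L^{2}$ lies in
$O(\lambda^{\eps})$ classes modulo $r$, and $v$ determines $i,j$ up to
$O(\lambda^{\eps})$ choices. So the number of pairs is
$$
\ll \lambda^{\eps}\sum_{r|n} \left( \frac{L^{2}}{r}+1 \right) \min(L,r)\,r^{1/2}
\ll \lambda^{2\eps} \left( L^{5/2}+L\lambda^{1/2} \right),
$$
which proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:3}}

\subsection{Notation and first bounds}

Take $V$ and $G$ as in Lemma~\ref{lem:hecke}, with $\upsilon \leq \min(c_{0},1/10)$.
Put $Y=V^{1/1000}$, $R=Y^{6}$ and $P=Y^{1/s_{0}}$, where the absolute constant
$s_{0} \geq 1$ comes from the sieve in Section~\ref{subsect:sieve}. Fix $B$ so large that
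Lemma~\ref{lem:flat} applies and
\begin{equation}
\label{eq:eta}
\lambda^{800\eta} \leq P.
\end{equation}

Let $\nu=\nu_{\mu/G}*\nu_{G}$ and $\nu'=\nu_{Y^{2}}*\nu_{N/Y^{2}}$. Then
$\nu(\alpha) \ll \mu^{\eta-2}$ and $\nu'(\beta) \ll N^{\eta-2}$. Both measures are flat
up to a level exceeding $RY$; let $\Delta$ and $\Delta'$ be the associated functions.

Let $\cX_{z}$ be the set of $\alpha$ in the support of $\nu$ with
$z \equiv n\alpha_{22} \bmod \alpha_{21}$, or equivalently
$z\alpha_{11} \equiv n \bmod \alpha_{21}$. Let $\cY_{z}$ be the set of $\beta$ in the
support of $\nu'$ with $\beta_{11}=z$. Each $\alpha_{21}$ allows
$O(\gcd(n,\alpha_{21}))$ values of $\alpha_{11}$, so
\begin{equation}
\label{eq:XY}
|\cX_{z}| \ll \mu\lambda^{\eps}, \qquad |\cY_{z}| \ll N.
\end{equation}

Writing $c_{k}(\cdot)$ for the Ramanujan sum, put
$$
F(z)=\sum_{\alpha \in \cX_{z}}\nu(\alpha)\alpha_{21}
=\sum_{\alpha}\nu(\alpha)\sum_{k|\alpha_{21}}c_{k}(z-n\alpha_{22}).
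$$
Let $F_{0}(z)$ be the part of the last sum with $k \leq R$. By \eqref{eq:XY},
$F \ll \lambda^{\eta}$. For $j|k$, the set where $k|\alpha_{21}$ and $j|z-n\alpha_{22}$
has Haar measure at most $\gcd(j,n)/(k\varphi(j))$. As $|c_{k}(x)| \leq \gcd(k,x)$,
flatness gives $F_{0} \ll \lambda^{\eps}$.

\subsection{Sums over progressions}

We claim that, for every arithmetic progression $\cP$ of integers $z \ll N$ with common
difference $r \leq R$,
\begin{equation}
\label{eq:AP}
\sum_{z \in \cP} \left( F(z)-F_{0}(z) \right) \ll N\lambda^{2\eta}V^{-1/4}.
\end{equation}

Within this error, we may instead sum over a whole class $z \equiv z_{0} \bmod r$, with
a weight $\Phi(z/N)$ as in Lemma~\ref{lem:hecke}. In the sum of $F$, write
$z=n\alpha_{22}-p\alpha_{21}$ and $\alpha=\gamma g$, and split $\gamma$, $g$ and $p$ into
classes modulo $r$. The weight $\alpha_{21}=\gamma_{21}g_{11}+\gamma_{22}g_{21}$ is a sum
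of two products. So $O(R^{7})$ applications of Lemma~\ref{lem:hecke} evaluate this sum as
$$
\frac{N}{r}\int\Phi \cdot \sum_{\alpha}\nu(\alpha)\,
\#\{p \bmod r : n\alpha_{22}-p\alpha_{21} \equiv z_{0}\}
+O \left( R^{7}N\lambda^{2\eta}V^{-3/4} \right).
$$
Now
\begin{equation}
\label{eq:count}
\#\{p \bmod r : n\alpha_{22}-p\alpha_{21} \equiv z_{0}\}
=\sum_{k|\gcd(r,\alpha_{21})}c_{k}(z_{0}-n\alpha_{22}).
\end{equation}
Hence, up to $O(R^{3}V^{1/4})$, the terms of $F_{0}$ with $k|r$ give the same main term.
Those with $k \nmid r$ give $O(R^{3}V^{1/4})$ by partial summation. This proves
\eqref{eq:AP}.

\subsection{A bilinear estimate}

As in \cite{BK}, we use the fact that $\beta_{11}$ is a bilinear form. Let $r \leq Y$.
Put $\Psi(z)=F(z)-F_{0}(z)$ if $r|z$ and $1 \leq z \leq CN$, and $\Psi(z)=0$ otherwise,
where the constant $C$ is so large that $\beta_{11} \leq CN$ on the support of $\nu'$.
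We claim that
\begin{equation}
\label{eq:bilinear}
\sum_{\beta}\nu'(\beta)\Psi(\beta_{11}) \ll Y^{-3/2}.
\end{equation}

By the definition of $\nu'$, we have $\beta_{11}=\bb \cdot \bc$ for independent random
vectors $\bb$ and $\bc$. They are positive and primitive, of sizes $\asymp Y^{2}$ and
$\asymp N/Y^{2}$. They take each value with probability $\ll \lambda^{\eta}Y^{-4}$ and
$\ll \lambda^{\eta}Y^{4}/N^{2}$ respectively. By the Cauchy--Schwarz inequality, the
square of the left-hand side of \eqref{eq:bilinear} is
$$
\ll \frac{\lambda^{\eta}Y^{4}}{N^{2}}\,
{\mathbb E}\sum_{\bc}\Psi(\bb \cdot \bc)\Psi(\bb' \cdot \bc).
$$
Here $\bb'$ is an independent copy of $\bb$, and $\bc$ now runs over all the integer
points of a square of side $O(N/Y^{2})$.

The event $\bb=\bb'$ contributes $O(\lambda^{4\eta}Y^{-4})$. If $\bb \neq \bb'$, then we
sum along each of the $O(N)$ lines on which $\bb' \cdot \bc$ is constant. There
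$\bb \cdot \bc$ runs through a progression with difference
$0<|\det(\bb,\bb')| \ll Y^{4}$, so \eqref{eq:AP} applies to the multiples of $r$ in it.
These terms contribute $O(\lambda^{4\eta}Y^{4}V^{-1/4})$. With \eqref{eq:eta}, this proves
\eqref{eq:bilinear}.

\subsection{The sieve}
\label{subsect:sieve}

By flatness, for $r \leq Y$,
$$
\sum_{r|\beta_{11}}\nu'(\beta)F_{0}(\beta_{11})
=\sum_{k \leq R}\ \iint_{k|\alpha_{21},\ r|\beta_{11}}
c_{k}(\beta_{11}-n\alpha_{22})\Delta(\alpha)\Delta'(\beta)\,d\alpha\,d\beta.
$$
We extend this sum to all $k$ dividing $R!$, as follows.

For a prime $\ell$ and Haar-distributed $\beta$, the density of $\beta_{11}$ in
$\bbZ_{\ell}$ is $\ell/(\ell+1)$ on $\ell\bbZ_{\ell}$ and $\ell^{2}/(\ell^{2}-1)$
elsewhere. If $\beta$ is confined to a class modulo $\ell^{i}$ with $i \geq 1$, then
$\beta_{11}$ is uniform in a class modulo $\ell^{i}$. So, for a reduced fraction $h/k$,
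the mean of $e(h\beta_{11}/k)$ over a class modulo $j$ is $O(j^{2}/k^{2})$. Therefore
$\int e(h\beta_{11}/k)\Delta'(\beta)\,d\beta \ll k^{-2}$. Detect the condition
$r|\beta_{11}$ with additive characters, and note that $k|\alpha_{21}$ has measure at most
$1/k$. We find that the $k$-th term above is $O(r^{2}/k^{2})$, for every $k$. So the
extension costs $O(Y^{2}/R)$.

Together with \eqref{eq:count} and \eqref{eq:bilinear}, this gives
\begin{equation}
\label{eq:level}
\sum_{r|\beta_{11}}\nu'(\beta)F(\beta_{11})
=\int_{r|\beta_{11}}\Delta(\alpha)\Delta'(\beta)\,d\kappa+O \left( Y^{-3/2} \right),
\end{equation}
where $\kappa$ is the positive measure
$$
d\kappa=\#\{p \bmod R! : n\alpha_{22}-p\alpha_{21} \equiv \beta_{11}\}\,d\alpha\,d\beta.
$$

The measure $\kappa$ is a product over the primes. For $\ell \leq R$, let $\pi_{\ell}$ be
the probability that $\ell|n\alpha_{22}-p\alpha_{21}$ when $\alpha$ and $p$ are uniform.
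It is $2/(\ell+1)$ if $\ell|n$ and $1/(\ell+1)$ otherwise. The factor of $\kappa$ at $\ell$
gives mass $\pi_{\ell}\ell/(\ell+1)$ to $\ell|\beta_{11}$ and mass
$(1-\pi_{\ell})\ell^{2}/(\ell^{2}-1)$ to its complement.

Call $z$ {\it rough} if it has no prime factor below $P$. Let $\Sigma$ be the
$\kappa$-measure of the set where $\beta_{11}$ is rough. Then
$\Sigma \geq \prod_{\ell \leq R}(1-\pi_{\ell}) \gg (\log\lambda)^{-2}$, and the sifting
densities are at most $2/(\ell+1)$. For a large absolute $s_{0}$, the fundamental lemma of
the sieve \cite[Lemma~6.3]{IK} therefore provides a function
$w(z)=\sum_{r|z,\, r \leq Y}\xi_{r}$, with $|\xi_{r}| \leq 1$, that is at most the indicator
function of the rough numbers and has $\int w(\beta_{11})\,d\kappa \geq 0.99\,\Sigma$. As
$1/4 \leq \Delta\Delta' \leq 4$,
$$
\int w(\beta_{11})\Delta\Delta'\,d\kappa \geq \Sigma/4-0.04\,\Sigma \gg (\log\lambda)^{-2}.
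$$
Summing \eqref{eq:level} with the weights $\xi_{r}$, and using the bounds for
$\nu(\alpha)$ and $\nu'(\beta)$, we obtain
$$
\sum_{z \text{ rough}}|\cX_{z}||\cY_{z}| \gg N\lambda^{1-\eta}(\log\lambda)^{-2}.
$$
By \eqref{eq:XY}, there are thus at least $N\lambda^{-2\eta}$ rough $z \asymp N$ with
\begin{equation}
\label{eq:rich}
|\cX_{z}||\cY_{z}| \geq \lambda^{1-2\eta}.
\end{equation}

\subsection{The prime $q$}

Let $\cQ$ consist of at least a quarter of the primes in $[Q,2Q]$. It suffices to prove the
conclusion of Theorem~\ref{thm:3} for one $q$ in each such set. For a Dirichlet character
$\chi$, let $S(\chi)$ be its mean over $\cQ$.

As $Q^{128}=N^{2}$, the large sieve \cite[Theorem~7.13]{IK} applied to $S(\chi)^{128}$ gives
$\sum|S(\chi)|^{256} \ll (\log\lambda)^{128}$, the sum being over primitive characters of
conductor $O(N)$. So at most $\lambda^{769\eta}$ of them have $|S(\chi)|>\lambda^{-3\eta}$.
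Discard those $z$ in \eqref{eq:rich} that are divisible by the conductor of such a
non-trivial character, or by a prime factor of $n$. Since $z$ is rough, any such divisor is
at least $P$. So we discard $O(\lambda^{769\eta}N/P)$ values, and by \eqref{eq:eta} there
remain $\gg N\lambda^{-2\eta}$.

Fix a remaining $z$. It has $O(1)$ prime factors in $\cQ$. Hence
$S(\chi) \ll \lambda^{-3\eta}$ for all non-principal $\chi$ modulo $z$, and
$S(\chi)=1-o(1)$ for the principal one. For $\alpha \in \cX_{z}$, the integer
$$
y(\alpha)=(n-z\alpha_{11})/\alpha_{21} \ll N
$$
is prime to $z$. It takes each value $O(\mu/N)$ times, because $(\alpha_{11},\alpha_{21})$
then lies on a line whose integer points are at least $z$ apart. For $\beta \in \cY_{z}$,
the entry $\beta_{12} \ll N$ is prime to $z$ and takes each value $O(1)$ times.

By orthogonality of characters and the Cauchy--Schwarz inequality, the mean over
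$q \in \cQ$ of the number of $(\alpha,\beta) \in \cX_{z} \times \cY_{z}$ with
$y(\alpha) \equiv q\beta_{12} \bmod z$ is
$$
(1-o(1))\frac{|\cX_{z}||\cY_{z}|}{\varphi(z)}+O \left( \mu\lambda^{-3\eta} \right)
\gg \mu\lambda^{-2\eta}.
$$
Summing over $z$, we find $q \in \cQ$ with $\gg \lambda^{1-4\eta}$ such pairs. For each of
them, write $y(\alpha)=kz+q\beta_{12}$. Then $k=-q\beta_{12}/\beta_{11}+O(1)$, and
$\Gamma=\beta\smat{1}{k}{0}{q}\alpha$ has $\Gamma_{11}=z\alpha_{11}+y(\alpha)\alpha_{21}=n$.

Finally, $z=n\alpha_{22}-\Gamma_{12}\alpha_{21}$, so
$\alpha_{22}/\alpha_{21}=\Gamma_{12}/n+O(\mu^{-2})$. Thus $\Gamma$ determines $\alpha$, and
then the first column of $\beta$, up to $O(1)$ choices. As $4\eta<0.001$, this completes
the proof.

\section{Proof of Theorem~\ref{thm:1}}

In this section all implied constants are absolute.

\subsection{The unit}

Let $J_{1},\ldots,J_{r}$ be any lattices in $K$. We shall find a lattice $J$ with
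$\delta(J) \gg 1$ that lies in none of their classes.

Let $u_{0}$ be a unit with $|\sigma_{1}u_{0}|>1$. Replacing it by a power, we may assume that
$u_{0} \equiv 1 \bmod 3$, and that $u_{0}$ preserves each $J_{i}$ and acts trivially on
$J_{i}/3J_{i}$. Put $\phi_{i}=\arg\sigma_{i}u_{0}$. If $\phi_{i}/\pi$ were rational, then a
power of $u_{0}$ would generate a real quadratic subfield. So, for each $i$, the integers $m$
with $|\sin 2m\phi_{i}|<1/2$ have density $1/3$. Choose a large $m$ outside both sets, and
put $u=u_{0}^{m}$ and $\lambda=|\sigma_{1}u|$.

Then $\omega=u^{2}$ satisfies the hypotheses on the unit in Lemma~\ref{lem:packed}, with
$T=\lambda^{2}$. Also $|\cos m\phi_{i}| \geq 1/4$. So the characteristic polynomial of $u$ is
\begin{equation}
\label{eq:charpoly}
X^{4}-n_{1}X^{3}+cX^{2}+n_{2}X+1, \qquad
\lambda/3 \leq |n_{i}| \leq 3\lambda, \quad c=\lambda^{2}+O(1).
\end{equation}

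\subsection{The matrices $\Gamma_{1}$ and $\Gamma_{2}$}
\label{subsect:cong}

By the Bombieri--Vinogradov theorem \cite[Theorem~17.1]{IK}, for almost all primes
$q \in [Q,2Q]$, every reduced class modulo $q$ contains $\gg N^{2}/(q\log\lambda)$ primes in
$[N^{2},2N^{2}]$. Choose such a $q$, not dividing $n_{1}n_{2}$, for which the conclusion of
Theorem~\ref{thm:3} holds for both $|n_{1}|$ and $|n_{2}|$. Replace $\alpha$ by $-\alpha$ when
$n_{i}<0$. We obtain two sets, $\cP_{1}$ and $\cP_{2}$, of matrices
$$
\Gamma_{i}=\beta_{i}H_{i}\alpha_{i}=\mat{n_{i}}{p_{i}}{p_{i}^{*}}{*},
\qquad H_{i}=\mat{1}{k_{i}}{0}{q},
$$
each with one chosen factorisation.

Cut $\beta_{i}=\beta_{i}'\beta_{i}''$ with $|\beta_{i}''| \asymp \sqrt{q}$. The slopes of the
two rows of $\beta_{i}''$ differ by $O(1/q)$, and the slope of the first row of $\beta_{i}$
lies between them. So the condition on $k_{i}$ in Theorem~\ref{thm:3} gives
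\begin{equation}
\label{eq:H}
k_{i} \ll q, \qquad \|\beta_{i}''H_{i}\| \ll \sqrt{q}, \qquad \|\Gamma_{i}\| \ll \lambda.
\end{equation}

Shrink $\cP_{i}$ so that the first column of $\beta_{i}$ is constant modulo $q$. We still have
$|\cP_{i}| \geq \lambda^{0.988}$. Since $q \nmid n_{i}$, we have $q \nmid (\beta_{i})_{11}$. So
$(\beta_{2}^{\tp}M_{j}\beta_{1})_{11}$ is prime to $q$ for at least one $j \in \{1,2\}$. Fix
this $j$, and fix a prime $a \in [N^{2},2N^{2}]$ with
\begin{equation}
\label{eq:a}
a \equiv (\beta_{2}^{\tp}M_{j}\beta_{1})_{11} \bmod q, \qquad a \nmid n_{0}n_{1}n_{2},
\end{equation}
where $n_{0}=cn_{1}n_{2}+n_{1}^{2}+n_{2}^{2}$. As $|n_{0}| \asymp \lambda^{4}$, the second
condition excludes only $O(1)$ primes.

We claim that there are $\Gamma_{i} \in \cP_{i}$ such that
\begin{equation}
\label{eq:Theta}
\Theta=qc+\tr \left( \Gamma_{1}M_{1}\Gamma_{2}^{\tp}M_{j} \right) \equiv 0 \pmod{a}.
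\end{equation}
Indeed, from $\det\Gamma_{i}=q$ we find that
$$
n_{1}n_{2}\Theta=\left( n_{1}n_{2}+n_{2}p_{1}+n_{1}p_{2} \right)
\left( jn_{1}n_{2}+n_{2}p_{1}^{*}+n_{1}p_{2}^{*} \right)+qn_{0}.
$$
By Lemma~\ref{lem:coll}, $(p_{i},p_{i}^{*})$ takes at least $\lambda^{0.98}$ values modulo $a$.
So we have two sets in ${\mathbb F}_{a}^{2}$, of sizes $L_{1},L_{2} \geq \lambda^{0.98}$, and we
need their sumset to meet the hyperbola $\xi\xi^{*}=-qn_{0} \neq 0$.

Here we argue as Iosevich and Rudnev \cite{IR} do for circles. The non-trivial Fourier
coefficients of the hyperbola are Kloosterman sums, of modulus at most $2\sqrt{a}$ by Weil's
bound. So the number of solutions is at least
$$
\frac{a-1}{a^{2}}L_{1}L_{2}-2\sqrt{aL_{1}L_{2}}.
$$
This is positive, because $a^{3/2} \ll \lambda^{0.96}$. We now fix $\Gamma_{1}$ and $\Gamma_{2}$
satisfying \eqref{eq:Theta}.

\subsection{The matrix $W$}

Choose an integer $l$ with $0 \leq k_{1}k_{2}+lq<q$, and put
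$$
h=\begin{pmatrix}
1 & k_{1} & 0 & l \\ 0 & q & -1 & -k_{2} \\ 0 & 1 & 0 & 0 \\ 0 & 0 & 0 & 1
\end{pmatrix}, \quad
Z=\frac{1}{q}\mat{k_{1}}{k_{1}k_{2}+lq}{-1}{-k_{2}}, \quad
Z'=\frac{1}{q}\mat{0}{0}{1}{0}.
$$
Then $Z$ is bounded, and multiplying out shows that
\begin{equation}
\label{eq:h}
h=U(Z')^{\tp}\diag \left( H_{1},q^{-1}H_{2} \right) U(Z) \in \SL_{4}(\bbZ).
\end{equation}
Write $\widehat{\alpha}=\diag(\alpha_{1},\alpha_{2})$, and similarly $\widehat{\beta}$,
$\widehat{\beta}'$ and $\widehat{\beta}''$. For integers $t$ and $t'$, put
$$
\gamma=\widehat{\beta}\,h\,\widehat{\alpha}, \qquad
W=\gamma S_{1}(t)\gamma^{\tp}S_{j}(t')^{\tp} \in \SL_{4}(\bbZ).
$$

With $D$ as in Lemma~\ref{lem:S}(b), \eqref{eq:h} gives
$$
\gamma=U \left( \beta_{1}^{-\tp}Z'\beta_{2}^{\tp} \right)^{\tp} D\,
U \left( \alpha_{1}^{-1}Z\alpha_{2} \right).
$$
By \eqref{eq:shift}, $W$ is therefore conjugate over $\bbQ$ to
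$DS_{1}(t+\rho)D^{\tp}S_{j}(t'+\rho')^{\tp}$, where
$$
\rho E=\alpha_{1}M_{1}\alpha_{2}^{\tp}Z^{\tp}-Z\alpha_{2}M_{1}\alpha_{1}^{\tp},
\qquad q\rho'=(\beta_{2}^{\tp}M_{j}\beta_{1})_{11}.
$$
In particular, $q\rho \in \bbZ$, $\rho \ll \mu^{2}$ and $\rho' \ll N^{2}/q$.

By \eqref{eq:a}, there is an integer $t' \ll N^{2}/q$ with $q(t'+\rho')=a$. With this choice,
the polynomial in Lemma~\ref{lem:S}(b) agrees with \eqref{eq:charpoly}, except that its middle
coefficient is
$$
c-at-\left( \Theta+aq\rho \right)/q.
$$
That polynomial has rational coefficients, and its roots are algebraic integers because $W$ is
integral. So $(\Theta+aq\rho)/q$ is an integer. By \eqref{eq:Theta}, it is divisible by the prime
$a \neq q$. Hence there is an integer $t$ for which the middle coefficient is $c$, and
$$
t=-\rho-\Theta/(aq) \ll \mu^{2}.
$$
For these $t$ and $t'$, the matrix $W$ has the characteristic polynomial of $u^{2}$.

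\subsection{The packing density}

Put $h_{1}=\widehat{\beta}''h$. Then $W$ is conjugate in $\SL_{4}(\bbZ)$ to
\begin{equation}
\label{eq:four}
h_{1} \cdot \left( \widehat{\alpha}\,S_{1}(t)\,\widehat{\alpha}^{\tp} \right) \cdot h_{1}^{\tp}
\cdot \left( (\widehat{\beta}')^{\tp}S_{j}(t')\,\widehat{\beta}' \right)^{\tp}.
\end{equation}
By Lemma~\ref{lem:S}(a), the second factor is $\mu^{2}$-tame and the fourth is $(N^{2}/q)$-tame.

By \eqref{eq:h},
$$
h_{1}=U \left( (\beta_{1}'')^{-\tp}Z'(\beta_{2}'')^{\tp} \right)^{\tp}
\diag \left( \beta_{1}''H_{1},q^{-1}\beta_{2}''H_{2} \right) U(Z).
$$
The outer factors are bounded, so \eqref{eq:H} gives $\langle h_{1} \rangle \ll \sqrt{q}$.
Exchanging the second and third columns of $h_{1}$ makes it block triangular, with diagonal blocks
$\beta_{1}''\diag(1,-1)$ and $\beta_{2}''$. By Lemma~\ref{lem:triang}, $h_{1}$ is $\sqrt{q}$-tame.

As $\mu N=\lambda$, the product \eqref{eq:four} is $\lambda^{2}$-tame. Lemma~\ref{lem:packed} now
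gives a lattice $J \subset K$ with $\delta(J) \gg 1$, on which $u^{2}$ acts by $W$ in a suitable
basis.

\subsection{The class of $J$}

We have $WS_{j}(t')^{-\tp}=\gamma S_{1}(t)\gamma^{\tp}$. The top left entry of the right-hand side
is $\gamma_{11}^{2}=n_{1}^{2}$, while that of $S_{j}(t')^{-\tp}$ is $0$. Since
$n_{1}=\tr u \equiv 4 \bmod 3$, it follows that $W \not\equiv I \bmod 3$. So $u^{2}$ acts
non-trivially on $J/3J$. It acts trivially on each $J_{i}/3J_{i}$, so $J$ is not in the class of any
$J_{i}$. This proves Theorem~\ref{thm:1}.

\section{Proof of Theorem~\ref{thm:2}}
\label{sect:thm2}

In view of Theorem~\ref{thm:1} and the real quadratic case \cite{W,Mc}, two kinds of field remain.
Implied constants may now depend on $K$.

\subsection{Quartic CM fields}

Let $K=K_{0}(\theta)$, where $K_{0}$ is real quadratic and $\theta^{2} \in K_{0}$ is totally
negative. For a lattice $J_{0} \subset K_{0}$, put $J=J_{0}+\theta J_{0}$. Then
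$|\disc J| \asymp |\disc J_{0}|^{2}$. For $x,y \in K_{0}$,
$$
\Nm_{K}(x+\theta y)=\Nm_{K_{0}}(x^{2}-\theta^{2}y^{2}) \gg \Nm_{K_{0}}(x)^{2}+\Nm_{K_{0}}(y)^{2}.
$$
So $\delta(J) \gg \delta(J_{0})^{2}$. The class of $J$ determines its ring of multipliers, which meets
$K_{0}$ in that of $J_{0}$. An order has only finitely many ideal classes. So infinitely many classes
with $\delta(J_{0}) \gg 1$ give infinitely many classes with $\delta(J) \gg 1$.

\subsection{Complex cubic fields}

Use the three embeddings of $K$ as coordinates, the real one first, so that elements of $K$ act as
diagonal matrices. In the imaginary quadratic field $\bbQ(\sqrt{\disc K})$, choose $b$ with
$b^{6} \notin \bbR$. Put
$$
b_{0}=\frac{b^{3}+\bar{b}^{3}}{2b\bar{b}}, \qquad
C=\begin{pmatrix} b_{0} & b & \bar{b} \\ \bar{b} & b_{0} & b \\ b & \bar{b} & b_{0} \end{pmatrix}.
$$
Galois conjugation permutes the entries of $C$ as it permutes the embeddings. So $C$ is a
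$\bbQ$-linear map of $K$.

We have $\det C=b_{0}(b_{0}^{2}-b\bar{b}) \neq 0$, and hence $C_{ii}(C^{-1})_{ii}=1$. The matrix with
entries $C_{ij}(C^{-1})_{ji}$ is circulant, with diagonal entries $1$ and row sums $1$. So it is the
identity plus a skew-symmetric matrix. It follows that $\tr(CuC^{-1}u)=\tr(u^{2})$ for all $u \in K$.
Applying this to $u$ and $u^{-1}$, we see that $CuC^{-1}u$ has the characteristic polynomial of
$u^{2}$.

Choose a unit $u_{0}$ with $\sigma_{1}u_{0}>2$ that is congruent to $1$ to a modulus so divisible that
$Cu_{0}C^{-1}$ preserves the ring of integers. In an integral basis,
$$
W_{m}=(Cu_{0}C^{-1})^{m}u_{0}^{m}
$$
is then $(\sigma_{1}u_{0})^{2m}$-tame. No positive power of $\sigma_{2}u_{0}$ is real. So
Lemma~\ref{lem:packed} applies to $W_{m}$ and $\omega=u_{0}^{2m}$ for infinitely many $m$, giving
lattices $J_{m}$ with $\delta(J_{m}) \gg 1$.

Suppose that infinitely many $J_{m}$ lie in one class. Take an irrational $\theta$ in their ring of
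multipliers. By Lemma~\ref{lem:packed}, the integer matrices by which $\theta$ acts on the $J_{m}$ are
bounded, so infinitely many of them coincide. The corresponding $W_{m}$ are polynomials in this one
matrix. Hence they commute with each other, and with
$$
\lim_{m \to \infty}(\sigma_{1}u_{0})^{-2m}W_{m}=(C^{-1})_{11}\,C\diag(1,0,0).
$$
So the first column of $C$ is an eigenvector of these $W_{m}$. It is also an eigenvector of
$Cu_{0}C^{-1}$, and therefore of $u_{0}^{m}$. This is impossible, as its entries are non-zero and
$u_{0}^{m}$ is diagonal but not scalar. So the $J_{m}$ lie in infinitely many classes, and
Theorem~\ref{thm:2} follows.

\section{Remarks on Zaremba's Conjecture}
\label{sect:remarks}

\subsection{The role of $q$}

Theorem~\ref{thm:3} with $q=1$ would give Zaremba's conjecture. Our proof says nothing about that
case, as it depends on averaging over $q$. The factor $\smat{1}{k}{0}{q}$ is harmless for us because
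it is a block of a matrix $h \in \SL_{4}(\bbZ)$, which the extra two dimensions make available.

\subsection{A shorter route from Zaremba's conjecture}

If Zaremba's conjecture is granted for all integers, as announced in \cite{Z}, then
Lemmas~\ref{lem:packed}--\ref{lem:S} suffice for Theorem~\ref{thm:1}. One takes
$\gamma=\diag(\alpha_{1},\alpha_{2})$ with $\alpha_{i} \in \pm\cG$ and $(\alpha_{i})_{11}=n_{i}$, and
then $j=t'=1$ and $t=-c-\tr(\alpha_{1}M_{1}\alpha_{2}^{\tp}M_{1})$. This is the quartic counterpart of
Mercat's implication for real quadratic fields.

\end{document}
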